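# The discrepancy character in the effective local Langlands correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a non-Archimedean local field of residual characteristic $p$. Bushnell and Henniart showed that the Langlands correspondence for $\mathrm{GL}_n(F)$ differs from an explicit "naïve" correspondence by a tamely ramified character $\mu$, and they determined $\mu$ on units. We give a closed formula for $\mu$, with no restriction on $F$, on $n$ or on the representation. It shows that $\mu^4=1$, and that the two correspondences coincide when $p=2$ and the representation is not essentially tame. Extensions of odd degree, including the non-Galois ones, are treated by a congruence between automorphic forms. Quadratic extensions are treated by means of Whittaker models.

---

Let $F$ be a non-Archimedean local field, of any characteristic, whose residue field has $q$ elements and characteristic $p$. This paper completes the comparison, made by Bushnell and Henniart in [7], between the Langlands correspondence for $\mathrm{GL}_n(F)$ and an explicit approximation to it.

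**1.** Let $\mathcal W_F$ be the Weil group of $F$ and $\mathcal P_F$ its wild inertia subgroup. Take an irreducible smooth representation $\alpha$ of $\mathcal P_F$. Its dimension $s$ is a power of $p$, and its stabilizer in $\mathcal W_F$ is $\mathcal W_{E_0}$ for a tame extension $E_0/F$.

Fix $m\ge1$ and put $n=ms[E_0:F]$. The Langlands correspondence $\sigma\mapsto{}^L\sigma$ matches the irreducible representations of $\mathcal W_F$ containing $\alpha$ with multiplicity $m$ with the cuspidal representations of $\mathrm{GL}_n(F)$ containing a certain simple character $\theta$. The group $X_1(E_0)$ of tame characters of $E_0^\times$ acts on the latter by twisting their types. This action is written $\odot$.

Taking the totally wildly ramified case as given, Bushnell and Henniart construct a second, explicit, bijection $\sigma\mapsto{}^N\sigma$. Their main result is:

**Comparison Theorem** [7, 7.3]. *There is a character $\mu^F_{m,\alpha}\in X_1(E_0)$ such that ${}^L\sigma=\mu^F_{m,\alpha}\odot{}^N\sigma$ for every such $\sigma$.*

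Let $E/E_0$ be unramified of degree $m$. The action of $\mu^F_{m,\alpha}$ determines, and is determined by, the *discrepancy character*
$$\mu=\mu^F_{m,\alpha}\circ \mathrm N_{E/E_0}\in X_1(E).$$

**2.** In the essentially tame case $s=1$, the character $\mu$ is the rectifier computed in [4], [5], [6]. Tam [21] and Oi and Tokimoto [19] have expressed it in terms of $\chi$-data. For $s>1$, the results of [7] leave an unramified factor of $\mu$ undetermined. When the Swan conductor is one, a single local constant fixes that factor [8, 3.1], but we know of no general formula.

There are two obstacles. First, the automorphic induction equation contains an unevaluated constant depending on $\theta$. Second, $E/F$ need not be a tower of cyclic extensions. The usual remedy for that is unramified base change, and it is inadequate here (cf. [7, 8.9]): if its degree is divisible by $p$, it cannot detect an unramified character of order $p$.

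**3.** Let $K/F$ be the maximal unramified sub-extension of $E/F$. Put $d=[K:F]$, $e=[E:K]$ and $q_K=q^d$, so that $n=des$. Fix a character $\psi$ of $F$ of level one, and let $\theta\in\mathcal C(\mathfrak a,\beta,\psi)$. As in [7, 2.7, 5.4], we embed $E$ in $\mathrm M_n(F)$ so that $E_0$ is the maximal tame subfield of $F[\beta]$ and $P=E[\beta]$ is a maximal subfield normalizing $\theta$. Thus $P/E$ is totally wildly ramified of degree $s$.

The group $C=E^\times/F^\times U^1_E$ acts on the symplectic $\mathbb F_p$-space $V=J^1(\beta,\mathfrak a)/H^1(\beta,\mathfrak a)$. This gives an elementary character $t^1_C(V):E^\times\to\{\pm1\}$, recalled in 1.1 below.

We define a tame character $\zeta$ of $E^\times$ as follows.

* If $e$ is odd, $\zeta$ is unramified and its value at a prime element is $\left(\frac{q_K}{e}\right)^{s}$ (Jacobi symbol).
* If $e$ is even, let $\iota$ be the involution of $E/K$, let $f$ be the minimal polynomial of $\beta$ over $E$, and form the resultant
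$$a=\operatorname{Res}(f,f^\iota)=\mathrm N_{P/E}\big(f^\iota(\beta)\big).$$
Since $K[\beta]=P$, we have $f^\iota\ne f$ and so $a\neq0$. Since $s$ is odd, $\iota a=-a$, so $a$ has odd valuation. Then $\zeta$ is the unique tame character such that
$$\zeta^4=1,\qquad \zeta|_{U_E}\text{ has order }2,\qquad \zeta(2a)=\lambda_{E/K}^{-1}.$$

Here $\lambda_{E/K}$ is the Langlands constant relative to $\psi_K=\psi\circ\mathrm{Tr}_{K/F}$. For even $e$, with $\eta$ the quadratic character of the residue field of $K$, its value is (cf. [1, 10.1])
$$\lambda_{E/K}=\eta\big((-1)^{e/2-1}e/2\big)\,q_K^{-1/2}\sum_{x\ne0}\eta(x)\psi_K(x).$$

**Discrepancy Theorem.** *Let $\omega$ be the unramified character of $E^\times$ of order $2$. For all $F$, $\alpha$ and $m$,*
$$\mu=t^1_C(V)\cdot\omega^{es(d-1)}\cdot\zeta .$$

In particular, $\mu$ depends only on the stratum $[\mathfrak a,\beta]$ and $\psi$, and not otherwise on $\theta$. Since $t^1_C(V)$ is trivial when $p=2$, we also get:

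**Corollary.**
1. *We have $\mu^4=1$. The order of $\mu$ is $4$ exactly when $e$ is even and $q_K\equiv3\pmod4$.*
2. *If $p=2$ and $\sigma$ is not essentially tame, then ${}^L\sigma={}^N\sigma$.*

The totally wildly ramified case remains an input, as it is in [7]. Given that input, the Langlands correspondence is now described with no undetermined constant.

**4.** We compute $\mu$ along a tower of fields from $F$ to $E$.

For a ramified step of odd prime degree $\ell$ (§3), the smaller group is the centralizer of an element of order $\ell$ modulo the centre. We compare automorphic forms on the two groups modulo $\ell$, using the Brauer homomorphism of Treumann and Venkatesh [22]. Clozel [10] used that idea to obtain mod $\ell$ automorphic induction for radical extensions of number fields. Feng [12] has proved a local version, and Cotner and Feng [11] have applied it to Yu's tame supercuspidals. Here we follow a wild type through the congruence, and then remove the ambiguity of $\ell$-power order by a rationality argument.

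For a ramified quadratic step (§§4–5), we evaluate the induction constant through Whittaker models, as [5] does when $s=1$. The answer is a resultant. We factor it over Galois orbits of roots, in the manner of [21].

For the unramified step (§6), we evaluate a formula already obtained in [7].

**Notation and conventions.** We follow [7], quoted with the numbering of its version of August 2012. Put $A=\mathrm M_n(F)$ and $G=A^\times$. Let $\mathfrak p$ be the radical of $\mathfrak a$, and let $H^1\subset J^1\subset\mathbf J$ be the groups attached to $\theta$. For $F\subset L\subset E$, a subscript $L$ denotes intersection with, or restriction to, the centralizer of $L$. The set of extended maximal simple types over $\theta$ is $\mathcal T(\theta)$, and $\pi(\Lambda)$ is the representation compactly induced by $\Lambda$. The roots of unity in $E$ of order prime to $p$ form the group $\boldsymbol\mu_E$.

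The Langlands constant is defined by $\varepsilon(\mathrm{Ind}_{L/F}\rho,\frac12,\psi)=\lambda_{L/F}^{\dim\rho}\,\varepsilon(\rho,\frac12,\psi_L)$. It satisfies
$$\lambda_{E/F}=\lambda_{E/L}\,\lambda_{L/F}^{[E:L]},\qquad \lambda_{L/F}^2=(\det\mathrm{Ind}_{L/F}1)(-1).$$
In particular $\lambda_{L/F}=\pm1$ if $L/F$ is totally tamely ramified of odd degree. The resultant of monic polynomials with roots $x_i$ and $x'_j$ is $\prod(x_i-x'_j)$.

## 1. Symplectic signs

We recall the invariants of [6, §3] and [7, §11] and note two of their properties.

**1.1.** Let $C$ be a finite abelian group of order prime to $p$. A symplectic $\mathbb F_pC$-module is an orthogonal sum of irreducible ones $M$, which are of two kinds.

* $M=X\oplus X^*$ with $X$ simple. Then $t^0_C(M)=1$, and $t^1_C(M;c)$ is the signature of $c$ as a permutation of $X$.
* $M\cong\mathbb F_{p^{2j}}$ is simple and $C$ acts through the group of $(p^j+1)$-th roots of unity. Then $t^0_C(M)=-1$, and $t^1_C(M;c)$ is $1$ or $-1$ according as the image of $c$ is or is not a square in that group.

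Both invariants are extended multiplicatively to orthogonal sums. Thus $t^0_C(M)=(-1)^{\operatorname{length}M}$, and $t^1_C(M)$ is a character of $C$ of order at most $2$.

For $c\in C$, put $t_{\langle c\rangle}(M)=t^0_{\langle c\rangle}(M)\,t^1_{\langle c\rangle}(M;c)$. Then
$$t_{\langle c\rangle}(M)=t^0_C(M/M^c)\,t^1_C(M;c).\tag{1.1.1}$$
If $M$ is irreducible and $c$ acts non-trivially, this is the formula of [7, 11.3]. If $c$ acts trivially, both sides are $1$.

**1.2. Lemma.** *Let $M$ be an irreducible symplectic $\mathbb F_pC$-module.*
1. *If some element of $C$ acts on $M$ with prime order $\ell$, then $|M|^{1/2}\equiv t^0_C(M)\pmod\ell$.*
2. *If the image in $\operatorname{Aut}M$ of a subgroup $D$ of $C$ has order at least $3$, then $t^0_D(M)=t^0_C(M)$ and $t^1_D(M)=t^1_C(M)|_D$.*

*Proof.* In (1), $\ell$ divides $|X|-1$ in the first case of 1.1 and $p^j+1$ in the second.

In (2), apply (1.1.1) to both $C$ and $D$. The character $t^1_D(M)/t^1_C(M)$ of $D$ then takes the constant value $t^0_D(M)/t^0_C(M)$ at every element acting non-trivially. The image of $D$ is cyclic, so there is $c\in D$ such that $c$ and $c^2$ both act non-trivially. The constant is therefore $1$. ∎

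## 2. Totally ramified representations

In §§2, 3 and 5 we assume $K=F$. Thus $m=1$ and $P=F[\beta]$ is totally ramified of degree $n=es$. We fix a prime element $\varpi_P$ of $P$ and put $y=\mathrm N_{P/E}(\varpi_P)$, a prime element of $E$.

**2.1.** We need the following facts from [7, 5.3, 7.3, 8.2, §12].

The sets $\mathcal T(\theta)$ and $\mathcal T(\theta_E)$ are principal homogeneous spaces over $X_1(E)$. There is an $X_1(E)$-bijection $\Lambda\mapsto\Lambda_E$ between them, characterized by
$$\operatorname{tr}\Lambda(x)=\epsilon_{E/F}\operatorname{tr}\Lambda_E(x),\qquad \epsilon_{E/F}=t^0_C(V)\,t^1_C(V;y),\tag{2.1.1}$$
for $x\in\mathbf J_E$ with $v_F(\det x)$ prime to $e$. If $\rho$ is an extension of $\alpha$ to $\mathcal W_E$ and ${}^L\rho=\pi(\Lambda_E)$, then
$${}^L(\mathrm{Ind}_{E/F}\,\rho)=\pi(\mu\odot\Lambda).\tag{2.1.2}$$
The character $\mu$ has finite order. Its restriction to $U_E$ is trivial if $e$ is odd, and of order $2$ if $e$ is even.

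**2.2.** Let $L/F$ be a sub-extension of $E/F$ of prime degree $\ell$, and put $k=n/\ell$. Let $\mu_L$ be the discrepancy character of $\alpha$ over $L$, and set $\nu=\mu/\mu_L$. For $\Lambda\in\mathcal T(\theta)$, define $\Lambda_L\in\mathcal T(\theta_L)$ by $(\Lambda_L)_E=\Lambda_E$. By (2.1.2):

(2.2.1) *The Langlands parameter of $\pi(\nu\odot\Lambda)$ is induced from that of $\pi(\Lambda_L)$.*

Let $V'$ be the orthogonal complement of $V_L$ in $V$. Then
$$\epsilon_{E/F}\,\epsilon_{E/L}=t^0_C(V')\,t^1_C(V';y).\tag{2.2.2}$$

**Prime Degree Theorem.** *Write $\nu=t^1_C(V')\,\chi$.*
1. *If $\ell$ is odd, then $\chi$ is unramified and $\chi(y)=\left(\frac q\ell\right)^k$.*
2. *If $e\ge4$ is a power of $2$, then $\chi$ is unramified and $\chi(y)=\lambda_{L/F}^{-e/2}=\pm1$.*
3. *If $e=2$, then $\chi=\zeta$.*

The restriction of $\chi$ to units is known from 2.1, because $t^1_C(V')$ is unramified here. Only $\chi(y)$ is in question. We prove (1) in §3, and (2) and (3) in §5.

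**2.3. Corollary.** *If $K=F$, then $\mu=t^1_C(V)\,\zeta$.*

*Proof.* We use induction on $e$, the case $e=1$ being trivial. Choose $\ell$ odd if possible, and let $\zeta_L$ be the character $\zeta$ for the base field $L$. We must check that $\zeta=\zeta_L\chi$.

For odd $e$, we have $k\equiv s\pmod 2$, and the equality is the multiplicativity of the Jacobi symbol. For even $e$ and odd $\ell$, both $k$ and $[E:L]$ are even, so $\chi=1$ and $\lambda_{E/F}=\lambda_{E/L}$. If $e\geq4$ is a power of $2$, then $\zeta_L\chi(2a)=\lambda_{E/L}^{-1}\lambda_{L/F}^{-e/2}=\lambda_{E/F}^{-1}$, since $a$ has odd valuation. The case $e=2$ is part (3). ∎

## 3. Extensions of odd degree

In this section $\ell$ is odd and $L/F$ need not be Galois. Write $L=F[\xi]$, where $\xi^\ell$ is a prime element of $F$. Conjugation by $\xi$ is an automorphism of $G$ of order $\ell$, with fixed group $G_L$.

**3.1.** Identify $\mathbb C$ with $\overline{\mathbb Q}_\ell$, and choose $\Lambda\in\mathcal T(\theta)$ with finite image. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ containing the values of $\theta$, $\operatorname{tr}\Lambda$ and $\operatorname{tr}\Lambda_L$. Congruences are taken modulo the maximal ideal of $\overline{\mathbb Z}_\ell$.

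We use the following form of the Brauer homomorphism. Let $\xi$ act by conjugation, with order $\ell$, on a group $\mathcal G$, and let it stabilize a subgroup $\mathcal U$. Suppose that every $\xi$-stable coset $g\mathcal U$ meets the fixed group $\mathcal G^\xi$.

(3.1.1) *On $\xi$-invariant elements of the $\mathcal O$-valued Hecke algebra of $(\mathcal G,\mathcal U)$, restriction to $\mathcal G^\xi$ is multiplicative up to congruence.*

Indeed, for $h\in\mathcal G^\xi$ the terms of $\sum_{g\in\mathcal G/\mathcal U}f_1(g)f_2(g^{-1}h)$ are constant on $\xi$-orbits, and the non-trivial orbits have length $\ell$.

**3.2.** Put $N=\operatorname{Ker}\theta$, an open normal pro-$p$ subgroup of $\mathbf J$. Define $\Phi_0,\Phi_1\in\mathcal O[\mathbf J/N]$, supported on $H^1$ and $\varpi_PJ^1$ respectively, by
$$\Phi_0(x)=\frac{\theta(x)^{-1}}{(H^1:N)},\qquad \Phi_1(x)=\frac{\dim\Lambda}{(J^1:N)}\operatorname{tr}\Lambda(x^{-1}).$$
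Both are $\xi$-invariant, $\Phi_0$ is idempotent, and $\Phi_0\Phi_1=\Phi_1\Phi_0=\Phi_1$.

An irreducible representation of $G$ not killed by $\Phi_0$ contains $\theta$, so it equals $\pi(\phi\odot\Lambda)$ for some $\phi\in X_1(E)$. The image of $\Phi_0$ in it is the space of $\phi\odot\Lambda$, since $\theta$ is intertwined only by $\mathbf J$. By Schur orthogonality on $J^1$, the element $\Phi_1$ acts there as the scalar $\phi(y)$.

Define $\Phi_0'$, $\Phi_1'$ on $\mathbf J_L$ in the same way, using $\theta_L$ and $\Lambda_L$. Put $\epsilon=t^1_C(V';y)$.

**Lemma.** *We have $\Phi_0|_{G_L}\equiv\Phi_0'$ and $\Phi_1^j|_{G_L}\equiv(\epsilon\Phi_1')^j$ for all $j\ge1$.*

*Proof.* As $N$ is a pro-$p$ group, each $\xi$-stable coset of $N$ contains a fixed point. So (3.1.1) applies to $(\mathbf J,N)$, and it suffices to treat $j=1$. Counting fixed points also gives $(H^1:N)\equiv(H^1_L:N_L)$ and $(J^1:N)\equiv(J^1_L:N_L)$. The first congruence follows.

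Any element of $\varpi_PJ^1_L$ is $J^1_L$-conjugate to an element of $\mathbf J_E$ [7, 8.1, proof of Lemma 2]. For $x$ in that coset, (2.1.1) over $F$ and over $L$ therefore gives
$$\operatorname{tr}\Lambda(x^{-1})=\epsilon_{E/F}\,\epsilon_{E/L}\operatorname{tr}\Lambda_L(x^{-1}).$$
The element $\xi$ has no non-zero fixed vector in $V'$, so $\dim\Lambda/\dim\Lambda_L=|V'|^{1/2}\equiv t^0_C(V')$ by 1.2 Lemma (1). Now apply (2.2.2). ∎

**3.3.** We construct global fields $\mathbf F_0\subset\mathbf F\subset\mathbf L=\mathbf F[\boldsymbol\xi]$ and $\mathbf F_0$-groups $\mathbf H\subset\mathbf G$ acting on $\mathbf L^k$.

In characteristic $p$, take $\mathbf F_0=\mathbf F=\mathbb F_q(\xi^\ell)$ and $\boldsymbol\xi=\xi$. Let $w_0$ be the place with completion $F$. Let $\mathbf G$ and $\mathbf H$ be the groups of $\mathbf F$-linear and $\mathbf L$-linear automorphisms of $\mathbf L^k$.

In characteristic zero, take a CM field $\mathbf F$, with maximal real subfield $\mathbf F_0$, having a place $w_0$ split over $\mathbf F_0$ with $\mathbf F_{w_0}=F$. Choose $b\in\mathbf F$ close to $\xi^\ell$ at $w_0$ and close to $1$ at $\bar w_0$. Adjoin $\boldsymbol\xi$ with $\boldsymbol\xi^\ell=b/\bar b$. Every complex conjugate of $\boldsymbol\xi$ has absolute value one, so $\mathbf L$ is a CM field and $\bar{\boldsymbol\xi}=\boldsymbol\xi^{-1}$. Let $\mathbf H$ be the unitary group of the form $\sum x_i\bar x_i'$ on $\mathbf L^k$, and let $\mathbf G$ be the unitary group of the trace of that form to $\mathbf F$. Both are compact at infinity.

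We may replace $\mathbf F_0$ by a totally real quadratic extension, split below $w_0$ and locally isomorphic to $\mathbf F$ at finitely many prescribed non-split finite places. We may therefore assume that $\mathbf F_0\neq\mathbb Q$, that $\mathbf F/\mathbf F_0$ is unramified at finite places and split above $\ell$, and that both groups are quasi-split at all finite places.

In either characteristic, $\boldsymbol\xi$ lies in $\mathbf G(\mathbf F_0)$, its centralizer is $\mathbf H$, and $\boldsymbol\xi^\ell$ is central. At the place $v_0$ of $\mathbf F_0$ below $w_0$, the two groups are $G$ and $G_L$, and $\boldsymbol\xi\in\xi F^\times$.

Call a finite place $w\nmid\ell$ of $\mathbf F$ *split* if it is split over $\mathbf F_0$; in characteristic $p$, every place counts as split. At the place below such a $w$, the group $\mathbf G$ is $\mathrm{GL}_n(\mathbf F_w)$. Let $\mathbb A$ be the adèle ring of $\mathbf F_0$. We use the following known theorem.

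(3.3.1) *Let $\Pi$ be an automorphic representation of $\mathbf G(\mathbb A)$, assumed in characteristic $p$ to be cuspidal with central character of finite order. There is a continuous $n$-dimensional $\ell$-adic Galois representation $r(\Pi)$ of $\mathbf F$ whose restriction to $\mathcal W_{\mathbf F_w}$, for every split $w$, agrees up to semisimplification with the Langlands parameter of $\Pi_w\otimes\|\det\|^{(1-n)/2}$.*

See [18, VI.9, VII.5] in characteristic $p$. In characteristic zero see [14, §2], which rests on work of Labesse, Shin, Chenevier–Harris and others. The same statement holds for $\mathbf H$, with $\mathbf L$ and $k$ in place of $\mathbf F$ and $n$.

**3.4.** Choose a compact open subgroup $U=\prod_{v\ne v_0}U_v$ of the adèlic group away from $v_0$, normalized by $\boldsymbol\xi$. Shrinking it at one auxiliary finite place, we arrange that $\mathbf G(\mathbf F_0)\cap H^1U=\{1\}$. In characteristic zero put $Z=\{1\}$. In characteristic $p$, let $Z$ be generated by a central prime element at the auxiliary place. The product formula shows that $\mathbf G(\mathbf F_0)\cap H^1UZ=\{1\}$ as well.

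Call a split place $w$, lying over $v\neq v_0$, *good* if $v$ is not the auxiliary place, $\boldsymbol\xi$ is a unit above $w$, and $U_v$ is the stabilizer of the standard lattice in $(\mathbf L\otimes\mathbf F_w)^k$. The good places have density one.

At a good place, $\mathfrak o_w[\boldsymbol\xi]$ is the maximal order of $\mathbf L\otimes\mathbf F_w$. So the $\boldsymbol\xi$-stable lattices form one orbit under $\mathbf H(\mathbf F_{0,v})=\prod_{u|w}\mathrm{GL}_k(\mathbf L_u)$. Thus (3.1.1) applies to the spherical Hecke algebra at $v$.

Let $\mathbb T_G$ be the tensor product of $\mathcal O[Y]$ with these spherical Hecke algebras. It acts on the finitely supported $\mathcal O$-valued functions on $\mathbf G(\mathbf F_0)\backslash\mathbf G(\mathbb A)/NUZ$, with $Y$ acting as $\Phi_1$. Let $M_G$ be the image of $\Phi_0$ in this module.

The $\mathcal O$-module $M_G$ is free of finite rank. In characteristic zero, the double coset space is finite. In characteristic $p$, an element of $M_G$ generates a cuspidal representation of $G$ by 3.2, so it is a cusp form. The cusp forms of given level invariant under $Z$ have finite dimension.

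Define $\mathbb T_H$ and $M_H$ likewise, using $\Phi'_0$, $\Phi'_1$ and $U\cap\mathbf H(\mathbb A)$. A bar denotes reduction modulo the maximal ideal of $\mathcal O$. Restriction of spherical functions, together with $Y\mapsto\epsilon Y$, defines a ring homomorphism $\mathrm{Br}:\overline{\mathbb T}_G\to\overline{\mathbb T}_H$.

**Congruence Lemma.** *There are systems of eigenvalues $\mathsf e_G:\mathbb T_G\to\overline{\mathbb Z}_\ell$ and $\mathsf e_H:\mathbb T_H\to\overline{\mathbb Z}_\ell$, occurring in $M_G\otimes\mathbb C$ and $M_H\otimes\mathbb C$, such that $\bar{\mathsf e}_G=\bar{\mathsf e}_H\circ\mathrm{Br}$.*

*Proof.* For $T\in\mathbb T_G$, let $f_T$ be the function on $\mathbf G(\mathbb A)/NUZ$ that defines the operator $T\Phi_0$. Form the finite sum
$$\mathcal L_G(T)=\sum_{\gamma\in\mathbf G(\mathbf F_0)}f_T(\gamma).$$
It is the value at $1$ of $T\Phi_0\delta$, where $\delta$ is the characteristic function of the trivial double coset. So $\overline{\mathcal L}_G$ vanishes on the annihilator $I_G$ of $\overline M_G$. Also $\mathcal L_G(1)=(H^1:N)^{-1}$ is a unit. Define $\mathcal L_H$ and $I_H$ in the same way.

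The function $f_T$ is invariant under conjugation by $\boldsymbol\xi$. Up to congruence, therefore, only the terms with $\gamma\in\mathbf H(\mathbf F_0)$ contribute. By 3.2 Lemma,
$$\overline{\mathcal L}_G=\overline{\mathcal L}_H\circ\mathrm{Br}.$$
This functional vanishes on the ideal $I_G+\mathrm{Br}^{-1}(I_H)$ but not at $1$. Hence some homomorphism $\overline{\mathbb T}_G\to\overline{\mathbb F}_\ell$ kills that ideal. It extends along the inclusion of finite rings $\overline{\mathbb T}_G/\mathrm{Br}^{-1}(I_H)\subset\overline{\mathbb T}_H/I_H$.

The images of $\mathbb T_G$ in $\operatorname{End}M_G$ and of $\mathbb T_H$ in $\operatorname{End}M_H$ are finite and flat over $\mathcal O$. So both homomorphisms lift to $\overline{\mathbb Z}_\ell$, and the lifts are the required systems. ∎

**3.5.** Let $\Pi$ and $\Pi'$ be automorphic representations of $\mathbf G(\mathbb A)$ and $\mathbf H(\mathbb A)$ affording $\mathsf e_G$ and $\mathsf e_H$. By 3.2, their components at $v_0$ are $\pi(\phi\odot\Lambda)$ and $\pi(\phi'\odot\Lambda_L)$, for some $\phi,\phi'\in X_1(E)$. These characters take unit values, because $r(\Pi)$ and $r(\Pi')$ preserve lattices. Comparing the eigenvalues of $Y$ gives
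$$\phi(y)\equiv\epsilon\,\phi'(y).\tag{3.5.1}$$

At a good place $w$, let $T_{w,j}$ be the characteristic function of the integral matrices whose determinant has valuation $j$. The unramified zeta integral [13, §6] gives
$$\sum_{j\ge0}\mathsf e_G(T_{w,j})X^j=\det\big(1-X\,r(\Pi)(\mathrm{Fr}_w)\big)^{-1},$$
with $\mathrm{Fr}_w$ a geometric Frobenius, and similarly for $\Pi'$. The restriction of $\sum_jT_{w,j}X^j$ to $\prod_{u|w}\mathrm{GL}_k(\mathbf L_u)$ is $\prod_{u|w}\sum_jT_{u,j}X^{jf(u|w)}$.

So $\mathrm{Fr}_w$ has congruent characteristic polynomials in $r(\Pi)$ and in $\mathrm{Ind}_{\mathbf L/\mathbf F}\,r(\Pi')$. By the theorems of Chebotarev and Brauer–Nesbitt, these two representations have the same semisimplified reduction.

We restrict to $\mathcal W_F$. Let $\mathrm{Ind}_{E/F}\,\rho$ be the parameter of $\pi(\Lambda)$, with $\rho$ extending $\alpha$. By (2.1.2) and (2.2.1), the representations
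$$\mathrm{Ind}_{E/F}\big(\phi\,\|\cdot\|^{(1-n)/2}\otimes\rho\big),\qquad \mathrm{Ind}_{E/F}\big(\phi'\nu\,\|\cdot\|^{(1-k)/2}\otimes\rho\big)$$
have the same semisimplified reduction.

Since $\mathcal P_F$ is a pro-$p$ group, the distinct conjugates of $\alpha$ remain irreducible and distinct on reduction. Taking $\bar\alpha$-isotypic parts, we see that the two inducing representations have isomorphic reductions. By Schur's lemma for $\bar\alpha$, the two twisting characters are congruent. Evaluating at $y$ and using (3.5.1), we get
$$\chi(y)=\epsilon\,\nu(y)\equiv q^{(n-k)/2}=\big(q^{(\ell-1)/2}\big)^k\equiv\Big(\frac q\ell\Big)^k .$$
As $\chi$ has finite order, $\chi(y)=\left(\frac q\ell\right)^ku$ for a root of unity $u$ of $\ell$-power order.

**3.6.** Since $\ell\nmid2p$, there is an automorphism $\varsigma$ of $\mathbb C$ that fixes $\sqrt p$ and all $p$-power roots of unity, and inverts all $\ell$-power roots of unity. The Langlands correspondence commutes with automorphisms of $\mathbb C$ fixing $\sqrt p$. This follows, in any characteristic, from its characterization by local constants of pairs; see [15, §7].

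The automorphism $\varsigma$ fixes $\theta$, and it commutes with $\Lambda\mapsto\Lambda_L$ by (2.1.1). Applying it to (2.2.1) gives ${}^\varsigma\nu\odot{}^\varsigma\Lambda=\nu\odot{}^\varsigma\Lambda$, whence ${}^\varsigma\nu=\nu$. Therefore $u=u^{-1}$, and so $u=1$. This proves part (1) of the Prime Degree Theorem. ∎

## 4. Simple characters and Whittaker data

In this section, $[\mathfrak a,l,0,\beta]$ is any simple stratum in $A=\operatorname{End}_F(W)$ such that $F[\beta]/F$ is totally ramified of degree $n=\dim W$.

**4.1.** For $b\in A$, write $\psi_b(u)=\psi(\operatorname{tr}b(u-1))$. Take $w\in W$, $w\ne0$. Let $U$ be the upper triangular unipotent group relative to the basis $w,\beta w,\dots,\beta^{n-1}w$. On $U$, the function $\psi_\beta$ is the non-degenerate character $\psi(\sum u_{i,i+1})$.

**Proposition.** *Every $\theta\in\mathcal C(\mathfrak a,\beta,\psi)$ agrees with $\psi_\beta$ on $U\cap H^1$.*

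The use of this flag goes back to [3]. Paškūnas and Stevens [20] report a gap in the argument there and work with a less explicit flag. We need the explicit one, so we give a proof.

**4.2.** Put $r=-k_0(\beta,\mathfrak a)$.

**Lemma.** *Suppose $r<l$. There is a simple stratum $[\mathfrak a,l,r,\gamma]$, equivalent to $[\mathfrak a,l,r,\beta]$, with the following properties. Let $\varphi$ be the minimal polynomial of $\gamma$. Put $n_0=\deg\varphi$, $n_1=n/n_0$, and $w_j=\varphi(\beta)^jw$ for $0\le j<n_1$. Then:*
1. *$W=\bigoplus_jF[\gamma]w_j$, and the corresponding projections lie in $\mathfrak a$;*
2. *$\gamma^iw_j=\beta^iw_j$ for $0\le i<n_0$.*

*Proof.* Start with any simple stratum $[\mathfrak a,l,r,\gamma]$ equivalent to $[\mathfrak a,l,r,\beta]$. Put $Q=F[\gamma]$, $c=\beta-\gamma\in\mathfrak p^{-r}$ and $B=\operatorname{End}_Q(W)$. Let $S:A\to B$ be a tame corestriction. Write $\upsilon$ for the valuations on $W$ and $A$ defined by the lattice chain of $\mathfrak a$. We use three facts.

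(a) The extension $Q/F$ is totally ramified, $n_0<n$, and $r$ is prime to $n_1$. Modulo $\mathfrak p^{1-r}$, the element $S(c)$ equals an element of valuation $-r$ normalizing $\mathfrak a$. This follows from [9, (2.2.8), (2.4.1)].

(b) For $x\in A$, there is $b\in B$ with $\upsilon(x-b)\ge\upsilon(\gamma x-x\gamma)+r+1$. This is [9, (1.4.10)], since $k_0(\gamma,\mathfrak a)<-r$.

(c) If $D\in A$ has rank one, then $\upsilon(S(D))=\upsilon(D)$. To see this, write $D=w'\otimes\lambda$ with $\lambda\in W^*$. By duality [9, (1.3.4)], $D$ lies in $\mathfrak p^j$ exactly when $\psi\circ\lambda$ is trivial on $\mathfrak p^{1-j}w'$. Likewise $S(D)$ lies in $\mathfrak p^j$ exactly when $\psi\circ\lambda$ is trivial on $(\mathfrak p^{1-j}\cap B)w'$. These two lattices coincide.

Take any non-zero $w'\in W$ and any $Q$-linear projection $\mathrm{pr}\in\mathfrak a$ onto $Qw'$. Define $g\in A$ by $g=g\,\mathrm{pr}$ and $g(\gamma^iw')=\beta^iw'$ for $0\le i<n_0$. Write $g=\mathrm{pr}+x$, so that $xw'=0$. Set
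$$D=\beta g-g\gamma=cg+\gamma x-x\gamma .$$
The map $D=D\,\mathrm{pr}$ kills $\gamma^iw'$ for $i<n_0-1$ and sends $\gamma^{n_0-1}w'$ to $\varphi(\beta)w'$. So it has rank one, and (c) gives
$$\upsilon(D)=\upsilon(S(cg))\ge\upsilon(g)-r.$$

Hence $\upsilon(\gamma x-x\gamma)\ge\upsilon(g)-r$. By (b), there is $b=b\,\mathrm{pr}\in B$ with $\upsilon(x-b)>\upsilon(g)$. Since $bw'=(b-x)w'$ and $b$ is $Q$-linear, we also have $\upsilon(b)>\upsilon(g)$. Thus $\upsilon(x)>\upsilon(g)$. This forces $\upsilon(g)=0$ and $x\in\mathfrak p$.

It follows that $S(D)\equiv S(c)\,\mathrm{pr}\pmod{\mathfrak p^{1-r}}$, so $\upsilon(D)=-r$ by (a) and (c). All non-zero vectors of $Qw'$ have the same valuation modulo $n_1$. The description of $D$ therefore gives
$$\upsilon(\varphi(\beta))\equiv\upsilon(D)=-r\pmod{n_1}.$$

By (a), the valuations of the $w_j$ are then distinct modulo $n_1$. So $W=\bigoplus Qw_j$, with projections $\mathrm{pr}_j\in\mathfrak a$. Apply the construction to each pair $(w_j,\mathrm{pr}_j)$, and let $g$ now denote the sum of the resulting maps. Then $g\in1+\mathfrak p$ and $\beta g-g\gamma\in\mathfrak p^{-r}$. The element $g\gamma g^{-1}$ has all the required properties. ∎

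**4.3.** We prove 4.1 Proposition by induction on $n$, the case $n=1$ being empty.

Let $u\in U\cap H^1$. By [9, 3.1], $u-1$ is the sum of an element of $F[\beta]$ and an element of $\mathfrak p^{[r/2]+1}$. As $u-1$ is not invertible, the first summand also lies in $\mathfrak p^{[r/2]+1}$. So $u\in H^{[r/2]+1}(\beta,\mathfrak a)$. If $r=l$, then $\theta=\psi_\beta$ on that group by definition.

Otherwise take $\gamma$ as in the lemma. Then $u\in H^{[r/2]+1}(\gamma,\mathfrak a)$, and $\theta(u)=\theta'(u)\,\psi_{\beta-\gamma}(u)$ for some $\theta'\in\mathcal C(\mathfrak a,\gamma,\psi)$ [9, (3.2.3), (3.2.5)].

By the lemma, $u$ is block upper triangular for the decomposition $W=\bigoplus F[\gamma]w_j$. Its $j$-th diagonal block is upper triangular unipotent for the basis $(\gamma^iw_j)_i$. By [2, Example 10.9], the group $H^1(\gamma,\mathfrak a)$ has an Iwahori decomposition relative to these blocks, the character $\theta'$ is trivial on the unipotent factors, and it restricts to a simple character for $\gamma$ on each block. By induction, $\theta'(u)=\psi_\gamma(u)$. Hence $\theta(u)=\psi_\beta(u)$. ∎

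## 5. Quadratic extensions

We return to §2, with $e$ a power of $2$ and $\ell=2$. Thus $p$ and $s$ are odd. Let $\varkappa$ be the quadratic character of $F^\times$ attached to $L/F$, and abbreviate $\lambda=\lambda_{L/F}$.

For $h\in G_L$, let $R(h)\in L$ be the resultant of the characteristic polynomial of $h$ over $L$ with its $L/F$-conjugate. Fix $c_1\in L^\times$ such that $c_1R(h)\in F$ for all $h$.

**5.1.** Up to a positive factor, the transfer factor for $L/F$ is $\varkappa(c_1R(h))$. The positive factor is $1$ when $h=\varpi_P^{\pm1}$. Let $c_\theta$ be the constant in the automorphic induction equation [7, (8.4.1)]. There, the twisted trace is formed with the operator of multiplication by $\varkappa\circ\det$ on the functions making up $\pi(\Lambda)$. By [7, 8.9 Corollary],
$$\nu(\mathrm N_{P/E}\,h)=\epsilon_{E/F}\,\epsilon_{E/L}\,c_\theta\,\varkappa(c_1R(h)),\qquad h=\varpi_P^{\pm1}.\tag{5.1.1}$$

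We also use a theorem of Henniart and Lemaire ([16], and [17] in positive characteristic).

(5.1.2) *Fix the transfer factor and a Whittaker datum for $G$. If the twisted trace is formed with the intertwining operator that fixes the Whittaker functional, then the constant in the automorphic induction equation does not depend on the cuspidal representation being induced.*

**Proposition.** *We have $\chi(y)=t^0_C(V')\,\lambda^{-k}\,\varkappa\big(R(\varpi_P)/R(\beta)\big)$.*

*Proof.* Take $U$ as in 4.1, and note that $U\cap\mathbf J=U\cap J^1$. By 4.1 Proposition, $\theta$ and $\psi_\beta$ define a character of $(U\cap J^1)H^1$. It occurs in $\Lambda$, because $\Lambda|_{J^1}$ is the only irreducible representation of $J^1$ containing $\theta$. So $\pi(\Lambda)$ has a $(U,\psi_\beta)$-Whittaker functional given by integrating functions over $U$. Multiplication by $\varkappa\circ\det$ fixes this functional.

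Fix an $F$-basis $\mathcal B$ and an $L$-basis $\mathcal B'$ of the underlying space $W$. Use the Whittaker datum defined by $\mathcal B$ and $\psi$. Let $g\in G$ carry $\mathcal B$ to $(\beta^iw)_{i<n}$. The two normalizations of the intertwining operator differ by $\varkappa(\det g)$. By (5.1.2), the product $c_\theta\,\varkappa(\det g)$ is independent of $\theta$.

Let $f_L$ be the characteristic polynomial of $\beta$ over $L$, and $f_L'$ its conjugate. Identify $W\otimes_FL$ with the product of $W$ and its conjugate. The map $X^i\mapsto\beta^iw$, on $L$-polynomials of degree less than $n$, factors through the reduction map to $L[X]/(f_L)\times L[X]/(f_L')$. In monomial bases, that reduction map has determinant $\pm R(\beta)$, the sign depending only on $k$. Hence
$$\det g=c_2\,\mathrm N_{L/F}(D)\,R(\beta).$$
Here $D$ is the determinant of $(\beta^iw)_{i<k}$ relative to $\mathcal B'$, and $c_2$ depends only on the two bases. So (5.1.1) becomes
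$$\nu(\mathrm N_{P/E}\,h)=\epsilon_{E/F}\,\epsilon_{E/L}\,c_0\,\varkappa\big(R(h)/R(\beta)\big),\tag{5.1.3}$$
with $c_0$ independent of $\beta$ and $\theta$.

To find $c_0$, keep $P$ and take the stratum with $\beta=h=\varpi_P^{-1}$. Then $V=0$, the type $\Lambda$ is a character, and $\Lambda_L$ is its restriction. So $c_0=\nu(\mathrm N_{P/E}\,\beta)$. By [8, 2.2 Lemma],
$$\varepsilon(\pi(\Lambda),\tfrac12,\psi)=\Lambda(\beta)^{-1}\psi(\operatorname{tr}\beta)=\varepsilon(\pi(\Lambda_L),\tfrac12,\psi_L).$$
Replacing $\Lambda$ by $\nu\odot\Lambda$ multiplies the left side by $c_0^{-1}$. By (2.2.1), the result is $\lambda^k$ times the right side. Thus $c_0=\lambda^{-k}$. The proposition follows from (5.1.3) and (2.2.2). ∎

**5.2.** Suppose $e=2$, so that $L=E$, $k=s$ and $R(\beta)=a$. The simple $\mathbb F_pC$-modules are one-dimensional, so $t^0_C(V')=1$.

Let $h_i$ be the roots of the minimal polynomial of $\varpi_P$ over $E$, and $h_j'$ those of its conjugate. Modulo $1$-units we have $h_i^s\equiv y$ and $h_j'^s\equiv-y$. As $s$ is a power of $p$, this gives $h_j'\equiv-h_i$ and $R(\varpi_P)\equiv(2y)^s$.

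The character $\zeta$ extends $\varkappa$. Indeed, both have order dividing $4$ and they agree on $U_F$. They also agree at $(2a)^2=-\mathrm N_{E/F}(2a)$, which has odd valuation in $F$, because $\lambda^{-2}=\varkappa(-1)$.

Now $\zeta(2)=\pm1$, and $\zeta(y)^2=\zeta(2a)^2=\lambda^{2}$. So 5.1 Proposition gives
$$\chi(y)=\lambda^{-s}\,\zeta(y)^s\,\zeta(2a)^{-1}=\zeta(y)\,\big(\zeta(y)/\lambda\big)^{s-1}=\zeta(y).$$
This proves part (3) of the Prime Degree Theorem.

**5.3.** Suppose $e\ge4$. Choose a prime element $\varpi$ of $E$ with $\varpi^e\in F$. Let $F'/F$ be generated by the $e$-th roots of unity, put $E'=EF'$, and let $v$ be the normalized valuation of $E'$.

For an $e$-th root of unity $z$, let $f^z$ be the image of $f$ under the embedding $\varpi\mapsto z\varpi$. For $z\neq1$, put $a_z=\operatorname{Res}(f,f^z)$. Call $z$ *symmetric* if $z^{-1}$ is $F$-conjugate to $z$.

Write $H^1=1+\mathfrak H$ and $J^1=1+\mathfrak J$, so that $V\cong\mathfrak J/\mathfrak H$. If $X$ is an $\mathfrak o_F$-module on which $\varpi$ acts by conjugation, let $X_z$ be the $z$-eigenspace in $X\otimes\mathfrak o_{F'}$. Let $n_z$ be the $\mathfrak o_{F'}$-length of $V_z$.

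**Parity Lemma.** *For $z\ne1$ we have $n_z=n_{z^{-1}}$. If $z$ is also symmetric, then $n_z\equiv s+v(a_z)\pmod2$.*

*Proof.* Left and right multiplication by $\beta$ make the left $E'$-space $A_z$ free of rank one over $E'[X,Y]/(f(X),f^{z^{-1}}(Y))$. So $\operatorname{ad}\beta$ has determinant $a_{z^{-1}}$ on $A_z$. This determinant is non-zero, since the centralizer of $\beta$ lies in $A_1$. It is conjugate to $-a_z$.

Let $\mathfrak H^*=\{x:\operatorname{tr}(x\mathfrak H)\subset\mathfrak p_F\}$. By [9, (3.1.16)], $\operatorname{ad}\beta(\mathfrak J)=\mathfrak H^*\cap\operatorname{ad}\beta(A)$. Hence
$$\operatorname{ad}\beta(\mathfrak J_z)=(\mathfrak H^*)_z\supset\mathfrak a_z\supset\mathfrak p_z\supset\mathfrak J_z .$$

Let $h_z$ and $j_z$ be the lengths of $\mathfrak p_z/\mathfrak H_z$ and $\mathfrak p_z/\mathfrak J_z$, so that $n_z=h_z-j_z$. By duality, the first step of the chain has length $h_{z^{-1}}$. The second has length $s$, because $\mathfrak a/\mathfrak p$ is a sum of $s$ copies of the regular representation of $C$. Therefore
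$$-v(a_z)=h_{z^{-1}}+s+j_z .$$
Comparing this with the same relation for $z^{-1}$ gives $n_z=n_{z^{-1}}$. If $z$ is symmetric, then $h_{z^{-1}}=h_z$, and the congruence follows. ∎

**5.4. Transfer Lemma.** *If $e\ge4$, then $\varkappa\big(R(\varpi_P)/R(\beta)\big)=t^0_C(V')$.*

*Proof.* We show that both sides equal $\prod(-1)^{n_z}$, the product being over the $F$-conjugacy classes of symmetric primitive $e$-th roots of unity $z$.

The eigenvalues of $\varpi$ on $V'$ are primitive $e$-th roots of unity. The class of $z$ contributes $n_z[\mathbb F_q(z):\mathbb F_p(z)]$ to the length of $V'$ over $\mathbb F_pC$. By the Parity Lemma, the non-symmetric classes cancel in pairs modulo $2$. For symmetric $z$, the involution of $\mathbb F_q(z)$ moves $z$, so the degree $[\mathbb F_q(z):\mathbb F_p(z)]$ is odd. This gives the stated value for $t^0_C(V')$.

Let $g$ be the minimal polynomial of $\varpi_P$ over $E$. Then
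$$\frac{R(\varpi_P)}{R(\beta)}=\prod_{\{x,x'\}}\frac{\operatorname{Res}(g^x,g^{x'})}{\operatorname{Res}(f^x,f^{x'})},$$
the product running over unordered pairs of $F$-embeddings of $E$ that differ on $L$. Each Galois orbit of pairs contains a pair $\{1,z\}$, where $z$ is primitive and is determined up to conjugacy and inversion. The orbit contributes $\mathrm N_{F_z/F}(b_z)$, where $F_z$ is the field of definition of the pair and $b_z=\operatorname{Res}(g,g^z)/a_z$.

If $z$ is not symmetric, then $F_z=E(z)$ contains $L$, so $\varkappa\circ\mathrm N_{F_z/F}=1$.

If $z$ is symmetric, then $E(z)=LF_z$ is quadratic over $F_z$. Its involution takes $z$ to $z^{-1}\ne z$, so this quadratic extension is unramified. Thus $\varkappa(\mathrm N_{F_z/F}\,b_z)=(-1)^{v(b_z)}$.

The roots of $g$ and $g^z$ have valuation $1/s$. The $s$-th power of the ratio of a root of $g^z$ to a root of $g$ reduces to $z\neq1$, so their difference also has valuation $1/s$. Hence $v(b_z)=s-v(a_z)\equiv n_z\pmod 2$. ∎

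The Transfer Lemma and 5.1 Proposition give $\chi(y)=\lambda^{-se/2}$. This equals $\lambda^{-e/2}$, since $\lambda^{e/2}=\pm1$ and $s$ is odd. The proof of the Prime Degree Theorem, and so of 2.3 Corollary, is complete. ∎

## 6. The unramified step and the Discrepancy Theorem

We now work in the general case. If $\alpha$ is trivial, the theorem is [7, (7.5.2)], so we assume it is not.

**6.1.** By [7, 12.1–12.2] we have $\mu=\mu'\mu_K$. Here $\mu_K$ is the discrepancy character of $\alpha$ over $K$, and $\mu'$ is the character denoted $\mu^{K/F}_\alpha$ in [7, 10.7]. By 2.3 Corollary,
$$\mu_K=t^1_C(V_K)\,\zeta .$$
Let $V''$ be the orthogonal complement of $V_K$ in $V$. The Discrepancy Theorem will therefore follow from:

**Proposition.** *We have $\mu'=t^1_C(V'')\,\omega^{es(d-1)}$.*

**6.2.** We recall what [7] proves about $\mu'$. Take prime elements $\varpi_F$ of $F$ and $\varpi$ of $E_0$ with $\varpi^e\in\varpi_F\boldsymbol\mu_E$. Now put $L=F[\varpi]$ and $d_L=[E:L]$. By [7, 10.7],
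$$\mu'|_{\boldsymbol\mu_E}=t^1_{\boldsymbol\mu_E}(V),\qquad\mu'(\varpi_F)=(-1)^{es(d-1)}.\tag{6.2.1}$$

By [7, (10.4.9), (10.5.1)], there are a primitive $d$-th root of unity $\kappa$, an integer $j$, and an element $h\in\mathbf J_E$ with $h^s\equiv\varpi_F^j\pmod{J^1}$, such that
$$\mu'(\varpi)^s=\mathsf S\cdot\kappa^{\,sn(d_L-1)/2e\,+\,jn(d-d_L)/2}\cdot\frac{\boldsymbol\delta_{K/F}(\varpi h)}{\boldsymbol\delta_{E/L}(\varpi h)},\tag{6.2.2}$$
where
$$\mathsf S=t_{\langle\varpi\rangle}(V)\,t_{\langle\varpi\rangle}(V_K)\,t^0_{\boldsymbol\mu_E}(V)\,t^0_{\boldsymbol\mu_E}(V_L).$$
By [7, (10.6.1), (10.6.2)], the quotient of transfer factors is $\kappa^{\mathsf v}$, with
$$\mathsf v=\tfrac12\,s\,v_F(\det\varpi h)\,\big(e(d-1)-(d_L-1)\big).$$

**6.3.** We evaluate (6.2.2). Since $v_F(\det\varpi h)=d(s+je)$, the total exponent of $\kappa$ is the integer $d\mathsf N/2$, where
$$\mathsf N=s^2e(d-1)+sje\big((e+1)(d-1)-2(d_L-1)\big)\equiv es(d-1)\pmod2 .$$
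The powers of $\kappa$ therefore contribute $(-1)^{es(d-1)}$.

The eigencharacters of $\boldsymbol\mu_E$ on $V$ are conjugates of characters $x\mapsto x^{q^i-1}$. Such a character has order $(q^d-1)/(q^{\gcd(i,d)}-1)$, which is either $1$ or at least $3$. The trivial one does not occur on $V''$. So 1.2 Lemma (2) applies, with $D$ the image of $\boldsymbol\mu_E$, to every irreducible summand of $V''$.

In particular, $t^1_{\boldsymbol\mu_E}(V)$ is the restriction of $t^1_C(V'')$. Put $M=V''/(V'')^{\varpi}$. As $V_L=V^\varpi$, the relation (1.1.1) and the same lemma give
$$\mathsf S=t^0_C(M)\,t^1_C(V'';\varpi)\,t^0_{\boldsymbol\mu_E}(M)=t^1_C(V'';\varpi).$$

Consider the quotient of the two characters in 6.1 Proposition. By (6.2.1), it is unramified and trivial at $\varpi_F$, so its order divides $e$. By (6.2.2), its order divides $s$. Since $e$ and $s$ are coprime, it is trivial. This proves the proposition, and with it the Discrepancy Theorem. ∎
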